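# Breuil's lattice conjecture over an arbitrary $p$-adic field, without genericity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd, let $K/\mathbf Q_p$ be any finite extension, and let $\bar\rho$ be any two-dimensional mod $p$ representation of $G_K$. We identify the minimal patched modules of lattices in tame types with pushforwards of explicit line bundles on a moduli space of Breuil–Kisin modules. At minimal level, this proves Breuil's lattice formula with no hypothesis on $K$ or $\bar\rho$. It also shows that the multiplicities of non-Steinberg Serre weights in mod $p$ cohomology are purely local.

## 1. Introduction

### Known results

Suppose that an eigenform on a quaternion algebra contains a tame type $\sigma$ of $\mathrm{GL}_2(\mathcal O_K)$ at a place above $p$. Integral cohomology then cuts out a lattice in $\sigma$. Breuil [Br] conjectured a formula for this lattice in terms of the local Galois representation. In an appendix, Dembélé conjectured multiplicity one at Iwahori level.

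Emerton, Gee and Savitt [EGS] proved both conjectures in their original setting, where $K$ is **unramified** and $\bar\rho$ is **generic**, for $p\ge5$ under the Taylor–Wiles condition. The lattice theorem has since been extended to $\mathrm{GL}_3$ by Le, Le Hung, Levin and Morra [LLLM], and to higher Hodge–Tate weights by Chan [Ch]. Both extensions keep the two hypotheses, as does the recent work [BHH+] on locality of mod $p$ cohomology.

We remove both hypotheses for tame types. Unlike [EGS], we need the level away from $p$ to be minimal.

### Notation

Let $p>2$. Let $K$ have ramification index $e$ and residue field $k$ of order $q=p^f$. Let $\mathbf F$ be a large finite field and put $\mathcal O=W(\mathbf F)$. We use the normalisations of [C2].

Let $\tau=\eta\oplus\eta'$ be a non-scalar tame inertial type, and let $\sigma$ be the associated representation of $\mathrm{GL}_2(k)$ over $\mathcal O[1/p]$. Put $f'=f$ for principal series types and $f'=2f$ for cuspidal types, and put $e'=p^{f'}-1$. In terms of fundamental characters with $\omega_{j+1}^p=\omega_j$, write
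$$\eta/\eta'=\prod_{j\in\mathbf Z/f'}\omega_j^{\gamma_j},\qquad 0\le\gamma_j\le p-1 .$$
The $\gamma_j$ are neither all $0$ nor all $p-1$.

A *profile* is a subset $J\subset\mathbf Z/f'$, subject in the cuspidal case to $j\in J\iff j+f\notin J$. It is determined by its intersection with $\{0,\dots,f-1\}$. Cardinalities, sums and products over profiles refer to this intersection, as does the symbol $\varnothing$. We write $J\triangle j$ for the profile obtained by flipping the index $j$ modulo $f$. With $\delta_J$ the indicator function, put
$$m_j(J)=\gamma_j+\delta_J(j-1)-\delta_J(j).$$
Call $j$ *bad* for $J$ if $m_j(J)\in\{-1,p\}$. Let $b(J)$ be the number of bad indices modulo $f$, and let $\mathcal P=\{J:b(J)=0\}$.

The reduction $\bar\sigma$ is multiplicity free, with constituents $\sigma_J$ for $J\in\mathcal P$ [C3, §2]. Let $L_J\subset\sigma$ be a stable lattice with cosocle $\sigma_J$. By Lemma 2.1 these lattices can be scaled so that
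$$p^nL_J\subset L_I\iff n\ge|J\setminus I|. \tag{1}$$

A *Breuil–Kisin module of type $\tau$* over a ring $A$ consists of rank two $A[[u]]$-modules $\mathfrak M_j$ with tame descent data, and maps $\Phi_j:\varphi^*\mathfrak M_{j-1}\to\mathfrak M_j$, where $\varphi(u)=u^p$. Put $v=u^{e'}$ and $k_j=\sum_{i<f'}p^i\gamma_{j-i}$, so that $pk_{j-1}=k_j+e'\gamma_j$. In local bases $\varepsilon_j,\varepsilon'_j$ on which inertia acts by $\eta,\eta'$, we have
$$\Phi_j=\begin{pmatrix}a_j&u^{e'-k_j}b_j\\ u^{k_j}c_j&d_j\end{pmatrix},\qquad a_jd_j-vb_jc_j\in E_j(v)\,A[[v]]^\times . \tag{2}$$
Here $a_j,b_j,c_j,d_j\in A[[v]]$, and the $E_j$ are the conjugates of an Eisenstein polynomial for $K$. In the cuspidal case, the data at $j+f$ are those at $j$ with $\eta$ and $\eta'$ exchanged.

Put $x_j=a_j(0)$ and $y_j=d_j(0)$. These are the Frobenius entries of the Dieudonné module $\mathfrak M/u\mathfrak M$, and $x_jy_j$ is $p$ times a unit.

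### The global theorem

Let $F$ be totally real with a single place above $p$, whose completion is $K$, and assume $[F(\zeta_p):F]>2$. Let $\bar r:G_F\to\mathrm{GL}_2(\mathbf F)$ be modular, and absolutely irreducible on $G_{F(\zeta_p)}$. Put $\bar\rho=\bar r|_{G_K}$. Let $B/F$ be a quaternion division algebra split at no more than one infinite place. Assume that each finite place $w$ ramified in $B$ satisfies $w\nmid p$ and $p\mid\#\bar r(I_w)$.

Let $H$ be the $\bar r$-part of the integral cohomology of $B$, in degree $0$ or $1$, with infinite level at $p$ and minimal level elsewhere (see §8). Put $\pi=(H/p)[\mathfrak m_{\bar r}]$.

**Theorem A.** *Let $r:G_F\to\mathrm{GL}_2(\mathcal O')$ be attached to an eigenform in $H\otimes\mathcal O'$, with $r|_{G_K}$ potentially Barsotti–Tate of type $\tau$. Let $x_j\in\mathcal O'$ come from the Breuil–Kisin module of $r|_{G_K}$. The lattice induced by $H\otimes\mathcal O'$ on a copy of $\sigma\otimes\mathcal O'$ in this eigenspace is homothetic to*
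$$\sum_{J\in\mathcal P}\Big(\prod_{j\in J}x_j\Big)L_J\otimes\mathcal O'.$$

If $\bar\sigma$ is irreducible there is only one homothety class. **From now on we assume that $\bar\sigma$ is reducible.** This excludes the cuspidal types with $f=1$ and $\gamma_0\in\{0,p-1\}$. Consequently bad indices occur only when $f\ge2$.

### The local theorem

Let $p>2$ and $\bar\rho$ be arbitrary. Let $R^\tau$ be the potentially Barsotti–Tate lifting ring of type $\tau$, assumed nonzero, and put $R=R^\tau[[t_1,\dots,t_h]]$.

Let $Y$ be the projective $R$-scheme of Breuil–Kisin models of the universal lift. Its closed fibre $X$ is the Kisin variety. Let $Y(J)\subset Y$ be defined by $x_j=0$ for $j\in J$ and $y_j=0$ for $j\notin J$.

The isotypic parts $W_{j,\eta}$ and $W_{j,\eta'}$ of $W_j=\operatorname{coker}\Phi_j$ are vector bundles of rank $e$. Define
$$\mathcal L_J=\bigotimes_{j\in J}\det W_{j,\eta}\otimes\bigotimes_{j\in J^c}\det W_{j,\eta'}.$$
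We will see that $\mathcal L_J=\mathcal L_\varnothing(\sum_{j\in J}\operatorname{div}x_j)$.

The representation $\sigma$ is self-dual up to the twist by its central character. Write $L^*\subset\sigma$ for the lattice dual to $L$. A *self-dual minimal patching functor* is an exact $\mathcal O$-linear functor $M$, from subquotients of sums of lattices in $\sigma$ to finite $R$-modules, satisfying:

* **(M1)** For every lattice $L$, the module $M(L)$ is maximal Cohen–Macaulay, of rank one on each component of $\operatorname{Spec}R$.
* **(M2)** $M(\sigma_J)$ is supported on the image of $Y(J)$.
* **(M3)** $M(L^*)\cong\operatorname{Hom}_R(M(L),\omega_R)$, where $\omega_R$ is the canonical module.

**Theorem B.** *For $J\in\mathcal P$, the bundle $\mathcal L_J$ is globally generated. For any such functor $M$ there are isomorphisms*
$$M(L_J)\cong H^0(Y,\mathcal L_J)\qquad(J\in\mathcal P)$$
*which all agree after inverting $p$.*

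Every lattice is a sum of multiples of the $L_J$, so this determines every $M(L)$.

**Corollary C.** *In the global setting, let $J\in\mathcal P$, and take homomorphisms over $\mathrm{GL}_2(\mathcal O_K)$.*

1. *$\dim\operatorname{Hom}(\sigma_J,\pi)$ is the minimal number of $R$-generators of the image of $H^0(Y,\mathcal L_J)\to H^0(Y(J),\mathcal L_J)$. The multiplicity of every non-Steinberg weight in the socle of $\pi$ depends only on $\bar\rho$.*
2. *If $X$ is a reduced point, then $\dim\operatorname{Hom}(L_J,\pi)=1$. This is the case whenever $e<\gamma_j<p-1-e$ for all $j$.*
3. *Suppose $0<m_j(J)<p-1$ for all $j$. Then $\dim\operatorname{Hom}(L_J,\pi)=1$ only if $X$ is a reduced point, and*
$$\dim\operatorname{Hom}(\sigma_J,\pi)\ge1+\dim (X\cap Y(J)).$$
*For principal series types and $e>p$, there are $\bar\rho$ for which this bound is at least $1+f\lfloor e/(p+1)\rfloor$.*

The lattices induced from the Iwahori subgroup are among the $L_J$. So parts 2 and 3 say exactly when Dembélé's multiplicity one holds for types with all $0<\gamma_j<p-1$.

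### Method

We use the idea of Kansal and Savoie [KS], who studied singularities of the mod $p$ Emerton–Gee stack for unramified $K$. The Breuil–Kisin resolution is an isomorphism outside codimension two on the target, and its failure is governed by projective lines attached to strings of extreme digits. A rank one Cohen–Macaulay sheaf can therefore be recognised on the resolution, where self-duality should single it out.

We carry this out in mixed characteristic and with arbitrary ramification. Self-duality was used by Manning [Ma] to determine patched modules from explicit class groups. Here no equations for $R$ are available, and its class group can contain $2$-torsion. The main work is to eliminate that ambiguity.

## 2. Lattices in tame types

Let $\epsilon_I\in\mathcal O[\mathrm{GL}_2(k)]$ be a primitive idempotent belonging to $\sigma_I$. Then $\epsilon_I\sigma$ is a line. Let $\operatorname{vol}_I(L)$ be the length of $\epsilon_IL$ relative to a fixed lattice in this line.

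We have $L\subset L'$ if and only if $\operatorname{vol}_IL\le\operatorname{vol}_IL'$ for all $I$. The volume of a sum of lattices is the maximum of their volumes. The lattice $L_J$ is the smallest one with its value of $\operatorname{vol}_J$.

**Lemma 2.1.** *The lattices and volumes can be normalised so that $\operatorname{vol}_I(L_J)=|I\cap J|$; equivalently, (1) holds. Then $\operatorname{vol}_I(L_J^*)-|I\cap J^c|$ is independent of $I$.*

*Proof.* The lattice $L_J^*$ is the largest one with its value of $\operatorname{vol}_J$. So $L_J^*$ and $L_I$ both maximise $\operatorname{vol}_I-\operatorname{vol}_J$, and the second assertion follows from the first.

For principal series types, (1) is proved in [Br, §2] and [EGS, §5.2]. Some cuspidal types are excluded in [EGS], so we treat the cuspidal case directly.

For a character $\chi=\prod\omega_j^{n_j}$ of $\mathbf F_{q^2}^\times$, let $\chi_j\in\mathbf R/\mathbf Z$ have base $p$ expansion $0.n_{j+1}n_{j+2}\cdots$. Regard characters of $k^\times$ as characters of $\mathbf F_{q^2}^\times$ through the norm. Braces denote fractional parts.

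The Kirillov model [PS] over $\overline{\mathbf Q}_p$ has a basis $w_\alpha$, indexed by the characters of $k^\times$, of eigenvectors for $\operatorname{diag}(t,1)$. Stickelberger's theorem gives the following valuations of Gauss sums.

* For $\chi\ne1$, the operator $A_\chi=\sum_{t\neq0}\chi(t)^{-1}\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ sends $w_\alpha$ to a multiple of $w_{\alpha\chi}$ of valuation $\sum_{j<f}\{\chi_j\}$.
* The Weyl element sends $w_\alpha$ to a multiple of $w_{\eta\eta'/\alpha}$ of valuation $\sum_{j<f}(\{\eta_j-\alpha_j\}+\{\eta'_j-\alpha_j\}-1)$.

Every upper unipotent element acts as an integral combination of $1$ and the $A_\chi$.

By the formula for $\sigma_I$ in [C3, §2], its weights have the form $\alpha=\eta'\prod\omega_j^{n_j}$, where $n_j\in[0,m_j(I)]$ if $j-1\notin I$ and $n_j\in[m_j(I),p-1]$ otherwise. Comparing expansions gives
$$j\in I\iff\{\alpha_j-\eta'_j\}>\{\eta_j-\eta'_j\}.$$
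Thus $I$ records which of the two arcs between $\eta_j$ and $\eta_j'$ contains $\alpha_j$. The lowest weight has the smallest digits, the highest has the largest, and the Weyl element exchanges them by reflecting each arc. So the lowest weight lies in the first half of each of its arcs, and the highest in the second half, midpoints allowed.

For a profile $J$, put $\vartheta_j=\eta_j$ if $j\in J$ and $\vartheta_j=\eta'_j$ otherwise. Define
$$\mu_J(\alpha)=\sum_{j<f}\{\alpha_j-\vartheta_j\},\qquad\Lambda_J=\bigoplus_\alpha p^{\mu_J(\alpha)}\overline{\mathbf Z}_p\,w_\alpha .$$
The two valuation formulas show that $\Lambda_J$ is stable. If $\alpha$ is a weight of $\sigma_I$, then $\mu_\varnothing(\alpha)-\mu_J(\alpha)$ equals $|I\cap J|$ plus a constant depending only on $J$.

It remains to show that $\Lambda_J$ is homothetic to $L_J\otimes\overline{\mathbf Z}_p$ for $J\in\mathcal P$. Let $\alpha$ be the lowest weight of $\sigma_J$ and $\beta$ the highest weight of any $\sigma_I$. Then $\{\alpha_j-\vartheta_j\}\le\{\beta_j-\vartheta_j\}$ for all $j$. Hence, if $\beta\ne\alpha$, the operator $A_{\beta/\alpha}$ maps the $\alpha$-line of $\Lambda_J$ onto its $\beta$-line. So the $\alpha$-line generates $\Lambda_J$, as required. ∎

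## 3. The resolution

Let $\mathcal C$ be the $p$-adic formal stack of the modules (2), and let $\mathcal Z$ be its scheme-theoretic image in the stack of étale $\varphi$-modules. These are the stacks $\mathcal C^{\tau,\mathrm{BT}}$ and $\mathcal Z^\tau$ of Caraiani, Emerton, Gee and Savitt. Indeed, their determinant condition and (2) both say that $v$ has characteristic polynomial $E_j$ on each isotypic part of $W_j$.

We use the following results. They are stated in the references over a finite extension of $\mathcal O$, and descend to $\mathcal O$.

**(F1)** ([C1, §5], [Ki1], [Ki2].) The stack $\mathcal Z$ is a $p$-adic formal algebraic stack, and $R$ is a versal ring for it. The fibre product $\mathcal C\times_{\mathcal Z}\operatorname{Spf}R$ is the completion of a projective $R$-scheme $Y$. Moreover $Y[1/p]=\operatorname{Spec}R[1/p]$, and this scheme is regular.

**(F2)** ([C2, Thm. 1.1 and §5.4], [C3, Thms. 1.3, 1.4].) The components of $\mathcal C_{\mathbf F}$ are the loci $\mathcal C(J)$ defined by the same equations as $Y(J)$. For $J\in\mathcal P$ they map birationally onto the distinct components $\mathcal Z(\sigma_J)$ of $\mathcal Z_{\rm red}$. The ring $R/p$ is generically reduced.

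**(F3)** ([C2, §4.2 and Prop. 5.1.8].) The points of a dense open subset of $\mathcal C(J)$ are extensions of two rank one modules. These modules are fixed up to unramified twist and have non-isomorphic étale $\varphi$-modules. The kernel of the map on their $\operatorname{Ext}^1$ given by inverting $u$ has dimension $b(J)$.

An étale $\varphi$-module arising in (F3) has at most two stable lines. Its models with prescribed submodule and quotient form a torsor under this kernel. Hence:
$$\text{the generic fibre of }\mathcal C(J)\text{ over its image has dimension at most }b(J). \tag{3}$$

By Artin approximation, $R/p^n$ is a completed local ring of a smooth chart of $\mathcal Z/p^n$. Therefore $Y/p^n\to\mathcal C/p^n$ is flat with geometrically regular fibres.

### A chart

Work over $\mathcal O/p^n$. Let $\mathcal H$ be the module of tuples of matrices of the shape (2), and let $\mathcal A\subset\mathcal H$ be the locus satisfying the determinant condition. Let $\mathfrak g$ be the ring of endomorphisms of the standard free module that respect the descent data, and put $G=\mathfrak g^\times$. Then $\mathcal C=[\mathcal A/G]$ for the action $\Phi\mapsto g\Phi\varphi(g)^{-1}$.

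Choose $c$ with $v^c\in(E_j)$ for all $j$, choose $N\gg c$, and put $G_N=1+v^N\mathfrak g$. We have $\Phi\varphi(G_N)\Phi^{-1}\subset G_{pN-c}$. Successive approximation, as in [PR, §2], shows that $G_N$ acts freely with orbits $\Phi+v^N\mathfrak g\Phi$.

Thus $\mathcal C=[T/(G/G_N)]$ with $T=\mathcal A/G_N$. The truncation $\mathcal A'=\mathcal A/v^{N+c}\mathcal H$ is a torsor over $T$ under the vector bundle
$$v^N\mathfrak g\Phi/v^{N+c}\mathcal H. \tag{4}$$
In particular, $\mathcal A'$ is a smooth chart of $\mathcal C$.

Call a point of $Y_{\mathbf F}$ *good* if $(a_j,b_j,c_j,d_j)(0)\neq0$ for every $j$. Call $j$ *degenerate* at a point if $x_j=y_j=0$ there.

**Lemma 3.1.**

1. *$Y$ is $\mathcal O$-flat, a local complete intersection, and regular in codimension at most $2$. Its special fibre is reduced, and each $Y(J)$ is normal.*
2. *At a good point with at most one degenerate index, $Y$ is regular and $Y_{\mathbf F}$ has normal crossings.*
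3. *Let $i\not\equiv i'\pmod f$. At a generic point of the locus in $Y(J)$ where $i$ and $i'$ degenerate, $Y$ has a three-dimensional ordinary double point $x_iy_i=\mathrm{unit}\cdot x_{i'}y_{i'}$.*

*Proof.* The scheme $\mathcal A'_{\mathbf F}$ is a product of $f$ copies of
$$V_e=\{ad-vbc\in v^e\cdot\mathrm{unit}\},$$
which is cut out by $e$ equations in an open subset of a space of truncated power series.

Where $a(0)$ or $d(0)$ is nonzero, solving for $d$ or $a$ shows that $V_e$ is smooth of codimension $e$. Where $b(0)$ or $c(0)$ is nonzero, solving for $c$ or $b$ shows that it has codimension $e$ and is smooth over $\{xy=0\}$.

The remaining locus is empty if $e=1$. If $e\ge2$, dividing the four entries by $v$ gives the equations of $V_{e-2}$. By induction this locus has codimension $4+(e-2)$ in the ambient space, hence codimension $2$ in $V_e$.

So $V_e$ is a reduced complete intersection, and $\mathcal A'$ is flat. The locus $a(0)=0$ in $V_e$ is also cut out by $e$ equations, and it is smooth in codimension one. It is therefore normal, and so is the locus $d(0)=0$. Their intersection has pure codimension one in $V_e$, so its generic points are good.

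Pull these statements back to $Y_{\mathbf F}$, and use (F1) and $x_jy_j=p\cdot\mathrm{unit}$. ∎

It follows that $S=H^0(Y,\mathcal O_Y)$ is the normalisation of $R$, and that
$$\operatorname{div}x_j=\sum_{I\ni j}Y(I).$$

## 4. The line bundles

Put $Y_n=Y\otimes_RR/\mathfrak m^n$. By the theorem on formal functions, a line bundle that is trivial on every $Y_n$ is trivial on $Y$. The same holds for global generation.

Consider any family of models inside a fixed étale $\varphi$-module over an Artinian local ring. Examples are $Y_n$ and the geometric fibres of $Y\to\operatorname{Spec}R$ in characteristic $p$. For a family of $v$-adic lattices $\Lambda$, put $[\Lambda]=\det(\Lambda_0/\Lambda)$, where $\Lambda_0$ is a large constant lattice. This is the pullback of a Plücker bundle, so it is globally generated. Define
$$P_j=[\mathfrak M_{j,\eta}],\qquad Q_j=[\mathfrak M_{j,\eta'}].$$
These lattices determine $\mathfrak M$, so $\bigotimes_j P_jQ_j$ is ample on $X$.

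**Proposition 4.1.** *On such a family,*
$$\mathcal L_J\cong\bigotimes_{j\bmod f}Q_{j-1}^{\,m_j(J)}P_{j-1}^{\,p-1-m_j(J)}. \tag{5}$$
*On $Y$, the bundle $\mathcal L_J$ is globally generated for $J\in\mathcal P$, and for every profile $J$,*
$$\mathcal L_J\cong\mathcal L_\varnothing\Big(\sum_{j\in J}\operatorname{div}x_j\Big)=\mathcal L_\varnothing\Big(\sum_I|I\cap J|\,Y(I)\Big). \tag{6}$$

*Proof.* The lattice $\mathfrak M_{j,\eta}$ has basis $\varepsilon_j,u^{k_j}\varepsilon'_j$. Its quotient by $u^{k_j}\mathfrak M_{j,\eta'}$ is $(\mathfrak M_j/u)_\eta$. Hence $(\mathfrak M_j/u)_\eta\cong Q_jP_j^{-1}$, and symmetrically $(\mathfrak M_j/u)_{\eta'}\cong P_jQ_j^{-1}$.

Since $\varphi$ is finite free of degree $p$ and linear over the coefficients, $[\varphi^*\Lambda]=[\Lambda]^p$. The relation $pk_{j-1}=k_j+e'\gamma_j$ shows that
$$(\varphi^*\mathfrak M_{j-1})_\eta\big/\varphi^*(\mathfrak M_{j-1,\eta})$$
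is filtered by $\gamma_j$ copies of $(\mathfrak M_{j-1}/u)_{\eta'}$. Exchanging $\eta$ and $\eta'$ replaces $\gamma_j$ by $p-1-\gamma_j$. Therefore
$$\det W_{j,\eta}=P_{j-1}^{p-\gamma_j}Q_{j-1}^{\gamma_j}P_j^{-1},\qquad \det W_{j,\eta'}=P_{j-1}^{p-1-\gamma_j}Q_{j-1}^{\gamma_j+1}Q_j^{-1}.$$

Multiplying gives (5), whose exponents are nonnegative when $J\in\mathcal P$. The ratio of these two determinants is $\mathcal Hom((\mathfrak M_{j-1}/u)_\eta,(\mathfrak M_j/u)_\eta)$, which has the section $x_j$. This gives (6). ∎

**Proposition 4.2.** *For every profile $J$, we have $\omega_Y\cong\mathcal L_J\otimes\mathcal L_{J^c}$.*

*Proof.* It suffices to prove this on each $Y_n$.

First, $\det\mathfrak M$ is constant on $Y_n$. The determinant of the universal lift is an unramified twist of a fixed character, so it has a model $\mathfrak D$ over $R/\mathfrak m^n$. Locally $\det\mathfrak M_j=z_j\mathfrak D_j$, where $z_j\in A((v))^\times$ and $\varphi(z_{j-1})/z_j\in A[[v]]^\times$. Over a field this forces $\operatorname{ord}z_j=0$. Over each successive square-zero thickening, the polar parts satisfy $\xi_j=\varphi(\xi_{j-1})$ and so vanish. Thus $\det\mathfrak M=\mathfrak D$, and we may choose local bases whose transition matrices lie in the subgroup $G^1\subset G$ of determinant one.

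Next, the relative cotangent bundle of a smooth chart of $\mathcal Z/p^n$ becomes trivial over the local ring $R/p^n$. Hence $\omega_Y|_{Y/p^n}$ is the pullback of $\omega_{\mathcal C/p^n}$. We compute the latter $G^1$-equivariantly on $\mathcal A'$.

The representations $\mathcal H/v^m\mathcal H$, $\mathfrak g/v^m\mathfrak g$ and $\mathfrak g/E\mathfrak g$ of $G^1$ have trivial determinant. Indeed, they are defined over $\mathcal O$ and their torus weights cancel in pairs. The equations $\det\Phi_j\bmod E_j$ are invariant, so $\omega_{\mathcal A'}$ is trivial by adjunction. By (4),
$$\omega_{\mathcal C}\cong\det(v^N\mathfrak g\Phi/v^{N+c}\mathcal H)\cong\det(\mathcal H/\mathfrak g\Phi)^{-1}.$$

Sending $\Psi\in\mathcal H$ to the adjugate of $E\Psi\Phi^{-1}$ identifies $\mathcal H$ with $\Phi\operatorname{Hom}(\mathfrak M,\varphi^*\mathfrak M)$. This gives an exact sequence
$$0\to\mathcal H/\mathfrak g\Phi\to\mathfrak g/E\mathfrak g\to\bigoplus_{j<f}\operatorname{Hom}(\mathfrak M_j,W_j)\to0,$$
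where homomorphisms respect the descent data. So $\omega_{\mathcal C}\cong\bigotimes_j\det\operatorname{Hom}(\mathfrak M_j,W_j)$.

A basis identifies $\operatorname{Hom}(\mathfrak M_j,W_j)$ with $W_{j,\eta}\oplus W_{j,\eta'}$. We check that the induced identification of determinants is independent of the basis. An element of $G^1$ is a product of unipotent and diagonal elements. The unipotent ones act with determinant one. So does $\operatorname{diag}(z,z^{-1})$, because $v$ has the same characteristic polynomial on the two summands. ∎

## 5. The contracted lines

Exchanging $\eta$ and $\eta'$ replaces $J$ by $J^c$ and $m_j$ by $p-1-m_j$. So it suffices to describe bad indices with $m_j(J)=-1$. This means $j-1\notin J$, $j\in J$ and $\gamma_j=0$.

**Lemma 5.1.** *Let $m_j(J)=-1$ and let $D$ be a component of $Y(J)$. Through a geometric generic point of $D$ there is a curve $C\cong\mathbf P^1$ in a geometric fibre of $D\to\operatorname{Spec}R$, with the following properties.*

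1. *$C$ lies in the regular locus of $Y$, and $D\cdot C=-2$.*
2. *Exactly two other components of $Y_{\mathbf F}$ meet $C$, each with intersection number $1$. Their profiles are $J\triangle(j-1)$ and $J\triangle j$.*
3. *For every profile $I$, we have $\deg\mathcal L_I|_C=\delta_I(j-1)-\delta_I(j)$. In particular $\deg\omega_Y|_C=0$.*

*For several bad indices, the constructions can be performed simultaneously and give a product of lines in $D$.*

*Proof.* Apply a constant matrix $g\in\mathrm{GL}_2$ to the basis $(\varepsilon_{j-1},u^{k_{j-1}}\varepsilon'_{j-1})$ of $\mathfrak M_{j-1,\eta}$. Use the resulting vectors $\varepsilon_{j-1},\varepsilon'_{j-1}$ to define a new $\mathfrak M_{j-1}$. This lattice depends exactly on the line spanned by the second column of $g$.

On $Y(J)$ we have $v\mid d_{j-1}$ and $v\mid a_j$. Also $pk_{j-1}=k_j$. Substitution in (2) shows that the effect on Frobenius is to multiply the integral matrices
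$$\begin{pmatrix}a_{j-1}&b_{j-1}\\c_{j-1}&d_{j-1}/v\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}a_j/v&b_j\\c_j&d_j\end{pmatrix}$$
by $g^{-1}$ on the left and by $g$ on the right, respectively. We obtain a line $C$ in $Y(J)$. Row and column operations commute, so several bad indices give a product of lines. These lie in $D$, which is a connected component of the normal scheme $Y(J)$.

On $C$, the sections $x_{j-1}$ and $y_j$ are linear forms. At a generic starting point they are nonzero and not proportional, since $\Phi_{j-1}$ and $\Phi_j$ vary independently in the chart. At their respective zeros we have $c_{j-1}(0)\neq0$ and $c_j(0)\ne0$. So every point of $C$ is good and has at most one degenerate index. This proves (2), and (1) follows from $\operatorname{div}(p)\cdot C=0$.

Finally, $Q_{j-1}$ has degree one on $C$, and the other bundles in (5) are trivial there. This gives (3). ∎

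Together with (F2), this shows that the exceptional divisors of $Y\to\operatorname{Spec}S$ are exactly the components of the $Y(J)$ with $J\notin\mathcal P$.

**Sliding a bad index.** Suppose $m_j(J)=-1$. Flipping $j$ raises $m_j$ to $0$ and lowers $m_{j+1}$ by one. Flipping $j-1$ raises $m_j$ to $0$ and lowers $m_{j-1}$ by one. In each case, either the value $-1$ moves to the neighbouring index or $b$ drops.

Continue in both directions. The process stops because the $\gamma_i$ are not all zero. We obtain profiles $J_0,\dots,J_n$, with $J$ among the interior terms, and consecutive indices $j_i=j_0+i$, such that
$$J_{i+1}=J_i\triangle j_i,\qquad m_{j_i}(J_i)=-1\ \ (0<i<n),\qquad b(J_0),\,b(J_n)<b(J). \tag{7}$$
All interior terms have $b(J_i)=b(J)$.

**Proposition 5.2.** *Let $I\in\mathcal P$. A rational section of $\mathcal L_I$ whose poles are all exceptional is regular.*

*Proof.* Let $\nu(J)\ge0$ be its largest pole order along a component of $Y(J)$. Suppose that the maximum $\nu$ of these numbers is positive. Among the profiles attaining it, choose $J$ with $b(J)$ minimal. Then $J\notin\mathcal P$. Form the sequence (7), and note that $\nu(J_0),\nu(J_n)<\nu$.

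Let $[r,s]\subset[1,n-1]$ be a maximal interval on which $\nu(J_i)=\nu$. For $i\in[r,s]$, choose a component with this pole order, and intersect its curve $C$ with the divisor of the section. The horizontal part of this divisor is effective and does not contain $C$. Lemma 5.1 gives
$$2\nu(J_i)\le\nu(J_{i-1})+\nu(J_{i+1})+\delta_I(j_{i-1})-\delta_I(j_i).$$
Summing over $[r,s]$ gives
$$2\nu\le\nu(J_{r-1})+\nu(J_{s+1})+1\le2\nu-1,$$
a contradiction. ∎

## 6. Double covers of the Kisin variety

The following paving is of the kind found by Hellmann [He] and Imai [Im] in the absence of descent data.

**Proposition 6.1.** $H^1_{\text{ét}}(X_{\overline{\mathbf F}},\mathbf Z/2)=0$.

*Proof.* Affine spaces have $H^1_c=0$, so it suffices to stratify the reduced scheme by affine spaces.

Let $(N_j)_{j\bmod f}$ be the étale $\varphi$-module of $\bar\rho$ over $\overline{\mathbf F}((v))$, without descent data. A point of $X$ is a tuple of inertia-stable lattices in the spaces $N_j\otimes\overline{\mathbf F}((u))$. Their type and determinant are prescribed, and the only further condition is that $\Phi$ be integral.

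*Suppose $N$ is reducible.* Choose bases $n_1,n_2$ of the $N_j$ in which Frobenius is upper triangular. Each lattice has the form
$$\langle u^{r_j}n_1,\ u^{s_j}(n_2+\xi_jn_1)\rangle,$$
with $\xi_j\in\overline{\mathbf F}((v))$ unique modulo series of order at least $(r_j-s_j)/e'$. For fixed $r_j$ and $s_j$, integrality of $\Phi$ is an affine-linear condition on $(\xi_j)$, since $\varphi$ is $\overline{\mathbf F}$-linear. This gives the required strata. They are finite in number and finite-dimensional because $X$ is of finite type.

*Suppose $N$ is irreducible.* It is induced from the unramified quadratic extension. We may therefore take the Frobenius matrices to be monomial, with entries in $\overline{\mathbf F}^\times v^{\mathbf Z}$, and with an odd number of them antidiagonal.

Give the diagonal lattice $\langle u^rn_1,u^sn_2\rangle$ the *position* $(r-s)/e'$. Frobenius acts on positions by maps $t\mapsto\pm pt+\text{integer}$. There is a unique tuple of real numbers $(\theta_j)$ fixed by these maps. No $\theta_j$ is an integer. Otherwise all of them would be, and after rescaling the bases each Frobenius matrix would be a power of $v$ times a constant matrix. That would make $N$ reducible.

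Let $U_j^\pm$ be the upper and lower unipotent groups whose off-diagonal entries have $v$-order greater than $\pm\theta_j$. The Bruhat cells for the Iwahori subgroup fixing $\theta_j$ are the sets $U_j^\pm\Lambda_j$. Here $\Lambda_j$ is diagonal, and the sign records the side of $\theta_j$ on which its position lies. If the position equals $\theta_j$, the cell is a point.

Frobenius carries $\Lambda_{j-1}$ to a diagonal lattice $\Lambda'_j$. It maps the group attached to $\Lambda_{j-1}$ linearly into the group attached to $\Lambda'_j$. On a product of cells, integrality reads $g'_j\Lambda_j'\subset g_j\Lambda_j$, where $g'_j$ is the image of $g_{j-1}$.

* If $g_j$ and $g'_j$ lie in the same root group, the condition is $\Lambda'_j\subset\Lambda_j$ together with a linear condition.
* If they lie in opposite root groups, rewrite $g_j^{-1}g'_j$ in the opposite order by the Iwahori factorisation. It becomes an element fixing $\Lambda_j$ times an element fixing $\Lambda_j'$. The condition is then just $\Lambda'_j\subset\Lambda_j$.

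So each nonempty stratum is a vector space. ∎

## 7. Proof of Theorem B

### Step 1. Reduction to a 2-torsion class

By (F1) and (F2), $R$ is regular in codimension one. By (M1), $M(L)$ is the intersection of its localisations at the primes of height one. It is therefore a reflexive $S$-module of rank one, as in [KS].

Let $Z_I$ be the image divisor of $Y(I)$, for $I\in\mathcal P$. At a generic point of $Z_I$, the module $M(L)/p$ has length one. By (M2), only $M(\sigma_I)$ contributes to this length. Exactness now gives
$$M(L')=M(L)\Big(\sum_{I\in\mathcal P}(\operatorname{vol}_IL'-\operatorname{vol}_IL)\,Z_I\Big). \tag{8}$$

Write $[\,\cdot\,]$ for classes in $\operatorname{Cl}(S)$, pushing forward divisors from $Y$. By (6), (8) and Lemma 2.1, the class
$$\mathfrak t=[M(L_J)]-[\mathcal L_J]$$
is independent of $J\in\mathcal P$, and $[M(L_J^*)]=[\mathcal L_{J^c}]+\mathfrak t$. By (M3) and Proposition 4.2, it follows that $2\mathfrak t=0$.

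Choose a divisor $\Delta$ representing $\mathfrak t$, and a rational function $g$ with $\operatorname{div}_S(g)=2\Delta$. We claim that **$g$ has even order along every prime divisor $D$ of $Y$.** This is clear for non-exceptional $D$.

### Step 2. One bad index

Let $D$ be a component of $Y(J)$ with $b(J)=1$, and let $z\in\operatorname{Spec}S$ be the image of its generic point. By (3) and Lemma 5.1, $\dim S_z=2$. So $Y'=Y\times_S\operatorname{Spec}S_z$ is a regular surface, by Lemma 3.1.

Form the sequence (7). Each geometric component of the curve $D\cap Y'$ is conjugate to the line of Lemma 5.1. Thus this curve meets exactly two other vertical components, whose profiles are adjacent to $J$ in (7). A neighbour whose profile is not in $\mathcal P$ is again exceptional over $z$, and the same argument applies to it.

The fibre over $z$ is connected. Hence the special fibre of $Y'$ is a chain $D_0+\dots+D_n$, where $D_i$ has profile $J_i$ and the exceptional curves are $D_1,\dots,D_{n-1}$. Let $C_i$ be the line attached to $D_i$.

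The bundle $\omega_Y$ has degree zero on each $C_i$. Relative vanishing for excellent surfaces [Ko, Thm. 10.4] shows that $S_z$ has a rational singularity. Consequently a line bundle on $Y'$ is determined by its degrees on the $C_i$ [Li, Thm. 12.1]. The matrix $(D_i\cdot C_{i'})$ is minus the Cartan matrix of type $A_{n-1}$. We obtain an injection
$$\kappa:\operatorname{Cl}(S_z)\hookrightarrow\mathbf Z/n,\qquad\kappa(\mathcal N)=\sum_{i=1}^{n-1}i\deg\mathcal N|_{C_i},\qquad\kappa(D_n)=-1 .$$

Put $d=|J_0\triangle J_n|$. The digits $\gamma_{j_1},\dots,\gamma_{j_{n-1}}$ all vanish, so there are two possibilities.

* If $n\le f$, then $d=n$ and $J_0$ contains $j_0,\dots,j_{n-1}$. Lemma 5.1 gives $\kappa(\mathcal L_{J_0})=0$.
* Otherwise $\tau$ is cuspidal and $n=f+1\ge3$. Then $d=n-2$, and $J_0$ contains $j_0,\dots,j_{n-2}$ but not $j_{n-1}$. Lemma 5.1 gives $\kappa(\mathcal L_{J_0})=-1$.

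Now we use the exactness of $M$ once more. Let $0<i<d$. By Lemma 2.1, a suitable multiple $L'$ of $L_{J_n}$ satisfies
$$\operatorname{vol}_{J_n}L'=\operatorname{vol}_{J_n}L_{J_0}+i,\qquad\operatorname{vol}_{J_0}L'=\operatorname{vol}_{J_0}L_{J_0}-(d-i).$$
The module
$$M(L_{J_0}+L')_z=M(L_{J_0})_z+M(L')_z$$
is a sum of two proper submodules. It is therefore not free of rank one over the local ring $S_z$. By (8), its class is $\kappa(M(L_{J_0}))-i$. Hence
$$\kappa(M(L_{J_0}))\notin\{1,\dots,d-1\}.$$

Suppose $\kappa(\mathfrak t)\ne0$. Then $n$ is even and $\kappa(\mathfrak t)=n/2$. In the first case, $\kappa(M(L_{J_0}))=n/2$. In the second case, $n\ge4$ and $\kappa(M(L_{J_0}))=n/2-1$. Both values lie in the excluded range.

Thus $\Delta$ is principal at $z$, so $g$ is a square times a unit of $S_z$. Hence $\operatorname{ord}_Dg$ is even.

### Step 3. Several bad indices

For a bad index $j$, let $\ell(j)$ be the length of the maximal run $\gamma_j=\gamma_{j-1}=\cdots$ ending at $j$. We use induction on $w(J)=\sum_{j\text{ bad}}\ell(j)$, the sum being taken modulo $f$.

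Flip $j-1$ for each $j$ in some nonempty set of bad indices. These indices $j$ cease to be bad. Any new bad index is one of the $j-1$. It satisfies $\gamma_{j-1}=\gamma_j$, and so $\ell(j-1)=\ell(j)-1$. Therefore $w$ strictly decreases.

Let $D$ be a component of $Y(J)$, and let $j,j'$ be bad indices that are distinct modulo $f$. Consider the surface $\mathbf P^1\times\mathbf P^1$ in $D$ given by Lemma 5.1. The index $j-1$ degenerates along a divisor of bidegree $(1,0)$ or $(1,1)$. The index $j'-1$ degenerates along a divisor of bidegree $(0,1)$ or $(1,1)$. These two divisors meet.

Since $D$ is a connected component of $Y(J)$, it therefore contains a double point as in Lemma 3.1(3). Four vertical components pass through this point. One is $D$. The other three have smaller $w$, so $g$ has even order along them.

Blowing up $(x_{j-1},x_{j'-1})$ gives a small resolution of the double point. Its exceptional line has intersection number $\pm1$ with each of the four components, and intersection number $0$ with $\operatorname{div}(g)$. The horizontal part of $\operatorname{div}(g)$ is even. Hence the sum of the four vertical orders is even, and so is $\operatorname{ord}_Dg$. This proves the claim.

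### Step 4. Conclusion

Since $p$ is odd, adjoining $\sqrt g$ gives a double cover of $Y$ that is étale in codimension one. By Lemma 3.1, $Y$ is regular in codimension two and is a local complete intersection. Purity for regular local rings, and for complete intersections of dimension at least three [SGA2, X.3.4], shows that the cover is étale everywhere.

By proper base change and Proposition 6.1, the cover splits after a finite unramified extension of $\mathcal O$. Over that extension $\Delta$ is principal. Faithfully flat descent over the semilocal ring $S$ gives $\mathfrak t=0$.

Fix $J\in\mathcal P$. We can now identify $M(L_J)$ with the module of rational sections of $\mathcal L_J$ having only exceptional poles. By (6), (8) and Lemma 2.1, the same identification works for all $J\in\mathcal P$ at once. By Proposition 5.2, these modules are the $H^0(Y,\mathcal L_J)$. Global generation was proved in Proposition 4.1. ∎

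## 8. Global applications

### Minimal level

Let $\psi$ be the Teichmüller lift of $\bar\chi_{\rm cyc}\det\bar r$. For each finite place $w\nmid p$, define a pair $(U_w,L_w)$ as follows.

* If $p\nmid\#\bar r(I_w)$, put $U_w=\mathrm{GL}_2(\mathcal O_w)$. Let $L_w$ be a lattice in the standard type attached to the prime-to-$p$ lift of $\bar r|_{I_w}$. This type is a character when the lift is scalar, and its reduction is always irreducible.
* Otherwise, since $p\ge5$, the representation $\bar r|_{I_w}$ is a character $\bar\chi$ times a nontrivial unipotent representation. Let $U_w$ be an Iwahori subgroup, or $\mathcal O_{B_w}^\times$ if $B$ ramifies at $w$. Put $L_w=[\bar\chi]\circ\mathrm{Nrd}$.

Each $L_w$ is self-dual up to the twist by $\psi\circ\mathrm{Nrd}$. Take the cohomology of level $\prod U_w$ and central character $\psi$, with coefficients in the dual of $\bigotimes L_w$. We define $H$ by localising it at $\mathfrak m_{\bar r}$ and taking the direct limit over levels at $p$.

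The hypothesis $[F(\zeta_p):F]>2$ ensures that all stabilisers, modulo the centre, have order prime to $p$. For a Shimura curve, the localised cohomology is the tensor product over the Hecke algebra of the two-dimensional Galois representation and a multiplicity module. We patch the multiplicity module.

### Verification of the axioms

Taylor–Wiles–Kisin patching ([Ki1], [GK], [EGS, §6]) gives an exact functor $M$, simultaneously for all tame types. The lifting rings at $w\nmid p$ are the minimal ones, which are formally smooth [CHT, §2.4.4]. After adjoining a variable for unramified twists, the patched ring of type $\tau$ therefore has the form $R$.

Each $M(L)$ is finite free over a power series ring $S_\infty$ of dimension $\dim R$. Its specialisations recover the duals of the corresponding spaces of forms.

*(M1).* Freeness over $S_\infty$ gives the Cohen–Macaulay property, so $M(L)[1/p]$ is locally free. Every component of $\operatorname{Spec}R[1/p]$ contains a modular point, by the existence of minimal modular lifts on prescribed potentially Barsotti–Tate components ([G, §3.1], [BLGG]). At such a point the rank is one, by multiplicity one and our choice of local types.

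*(M2).* By (M1) and [C3, Thms. 1.3, 1.4], for every tame type, including the scalar ones, the cycles of the $M(\sigma_J)$ have the same sum as the pullbacks of the $\mathcal Z(\sigma_J)$. Every non-Steinberg weight is an integral combination of reductions of tame types [C3]. So the two cycles agree weight by weight.

*(M3).* We follow the argument of [Ma]. At each Taylor–Wiles level $Q$, the spaces for $L$ and $L^*$ are in perfect duality, by summation over the finite double coset space or by Poincaré duality. In the second case the duality passes to the multiplicity modules, since $\bar r$ is absolutely irreducible.

Twist the pairing by the Atkin–Lehner elements at the primes of $Q$. The adjoint of $\operatorname{diag}(a,d)$ for the original pairing is $\operatorname{diag}(d,a)$, and the Atkin–Lehner element conjugates this back. So all Hecke and diamond operators become self-adjoint. If $\Delta_Q$ is the group of diamond operators, then
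$$(s,s')\mapsto\sum_{\delta\in\Delta_Q}\langle\delta^{-1}s,s'\rangle\,\delta$$
is a perfect Hecke-equivariant pairing over $\mathcal O[\Delta_Q]$. Including these pairings in the patching data gives
$$M(L^*)\cong\operatorname{Hom}_{S_\infty}(M(L),S_\infty)=\operatorname{Hom}_R(M(L),\omega_R).$$

### Proof of Theorem A

Let $\Lambda$ be the induced lattice. The eigenform gives a map $R\to\mathcal O'$, and
$$\operatorname{Hom}_{\mathrm{GL}_2(k)}(L,\Lambda)=\operatorname{Hom}_R(M(L),\mathcal O'),$$
functorially in $L$. This point lifts uniquely to $y\in Y(\mathcal O')$, which is the Breuil–Kisin module of $r|_{G_K}$.

By Theorem B, $M(L_J)$ generates $\mathcal L_J$. By (6), its image in $y^*\mathcal L_\varnothing[1/p]$ therefore spans $(\prod_{j\in J}x_j)^{-1}y^*\mathcal L_\varnothing$. After one common rescaling, we get
$$\operatorname{Hom}(L_J,\Lambda)=\Big(\prod_{j\in J}x_j\Big)\mathcal O'\qquad\text{for all }J\in\mathcal P.$$
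Finally $\Lambda=\sum_J\operatorname{Hom}(L_J,\Lambda)\,L_J$, because both sides have the same volumes. ∎

### Proof of Corollary C

For $V=L_J$ or $V=\sigma_J$, the space $\operatorname{Hom}(V,\pi)$ is dual to $M(V)/\mathfrak mM(V)$.

*Part 1.* By (8), the kernel of $M(L_J)\to M(\sigma_J)$ consists of the sections of $\mathcal L_J$ that vanish on $Y(J)$. This gives the formula.

It remains to see that every non-Steinberg weight $\bigotimes\operatorname{Sym}^{s_j}$ occurs, up to twist, in a type with reducible reduction. If some $s_j\ne0$, take the principal series with $\gamma_j=s_j$ and $J=\varnothing$. Otherwise take $J$ alternating, with $\gamma_j=1$ on $J$ and $\gamma_j=p-2$ off $J$. This type is principal series for even $f$ and cuspidal for odd $f$. If $R^\tau=0$, the multiplicity is zero.

*Part 2.* If $X$ is a reduced point, then $Y\to\operatorname{Spec}R$ is a closed immersion, and hence an isomorphism by (F1). So $M(L_J)\cong R$.

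Now take two models in the same étale $\varphi$-module over an Artinian $\mathbf F$-algebra. Their transition matrices satisfy $\varphi(g_{j-1})=\Phi_j^{-1}g_j\Phi'_j$. If $w$ is the largest pole order in $u$ of the $g_j$, then $pw\le w+ee'$. A positive pole order is at least $\min_j\min(k_j,e'-k_j)$. Under the stated bounds on $\gamma_j$, this exceeds $ee'/(p-1)$. So the two models coincide, and $X$ is a reduced point.

*Part 3.* By (5), $\mathcal L_J$ is relatively ample. Any $\mu$ generators of $M(\sigma_J)$ therefore define a finite map $Y(J)\to\mathbf P_R^{\mu-1}$, which gives the inequality. Likewise, if $M(L_J)$ is cyclic, then $Y$ is finite over $R$. In that case $Y=\operatorname{Spec}S$, and $S\cong M(L_J)$ is cyclic over $R$. Hence $Y=\operatorname{Spec}R$ and $X$ is a reduced point.

For the example, put $m=\lfloor e/(p+1)\rfloor\ge1$, and let $\bar\rho$ correspond to $\Phi_j=\operatorname{diag}(v^{e-m},v^m)$. Replace $\varepsilon'_j$ by $\varepsilon'_j+\xi_j\varepsilon_j$, with
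$$\xi_j\in u^{-k_j}\langle1,v^{-1},\dots,v^{1-m}\rangle .$$
The diagonal entries are unchanged. The new off-diagonal entry $v^{e-m}\varphi(\xi_{j-1})-v^m\xi_j$ is integral, since $pm\le e-m$. This gives an affine space of dimension $fm$ inside every $X\cap Y(J)$. ∎
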